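\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\mono}{\operatorname{mono}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calX}{\mathcal{X}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}

\title[Counting in the antiferromagnetic Potts model]{Counting in the antiferromagnetic Potts model up to and including the threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a fully polynomial randomised approximation scheme for the $q$-state antiferromagnetic Potts model with edge weight $\beta$, on every graph whose maximum degree $\Delta$ satisfies $(1-\beta)\Delta\le q$. For even $q\ge4$ the problem is known to be NP-hard as soon as this inequality fails. Equality is allowed, so we can approximately count proper $q$-colourings whenever $q\ge\Delta$; the best previous bound was $q\ge\Delta+2$. We view a Potts configuration as a proper colouring of a random subgraph. The difficulty is that this subgraph has vertices of degree above $q$. We show that, in a recent inequality of Mizgerd for colourings, these degrees can be replaced by their averages at no cost.
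\end{abstract}

\maketitle

\section{Introduction}

In the antiferromagnetic Potts model, each vertex of a graph receives one of $q$ colours, and each monochromatic edge multiplies the weight of the assignment by $\beta\in[0,1]$. At $\beta=0$ the total weight is the number of proper $q$-colourings. It has long been expected that, on graphs of maximum degree $\Delta$, approximating the total weight changes from easy to hard at
\[
\beta_c=1-q/\Delta .
\]
Below this value the model has several Gibbs measures on the infinite $\Delta$-regular tree. For proofs of uniqueness above it, when $q=3$ and when $\Delta$ is large, see \cite{GGY18,BBBR23}.

For $q=2$ the picture is complete. There are efficient algorithms above $\beta_c$ \cite{SST14} and at $\beta_c$ \cite{CCYZ25}, and the problem is NP-hard for $0<\beta<\beta_c$ \cite{SS14}. Galanis, \v{S}tefankovi\v{c} and Vigoda \cite{GSV15} extended the hardness to all even $q\ge4$ and all $0\le\beta<\beta_c$.

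The algorithmic half has remained open for $q\ge3$. Dobrushin's condition holds when $q>2(1-\beta)\Delta$ \cite{SS97}, which misses the threshold by a factor of two. Most later work concerns colourings, where the bounds $q>2\Delta$ of Jerrum \cite{Jer95} and $q>11\Delta/6$ of Vigoda \cite{Vig00} have very recently been improved to $q\ge\Delta+2$ \cite{Miz26}. This is the limit for single-site dynamics, which can freeze with $\Delta+1$ colours. It leaves open, for example, whether one can approximately count the $3$-colourings of a cubic graph.

In this paper we give a fully polynomial randomised approximation scheme (FPRAS) for all $q$, all $\Delta$ and all $\beta\ge\beta_c$.

\subsection{The model and the main result}

Let $G=(V,E)$ be a simple graph on $n$ vertices, and let $q\ge2$. For $\sigma\colon V\to[q]$, let $\mono(\sigma)$ be the number of monochromatic edges. With the convention $0^0=1$, the partition function and the Gibbs distribution are
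\[
Z=Z(\beta)=\sum_{\sigma}\beta^{\mono(\sigma)},\qquad \mu(\sigma)=\mu_\beta(\sigma)=\beta^{\mono(\sigma)}/Z .
\]

\newcommand{\statemain}{There is a randomised algorithm that takes a graph $G$ of maximum degree $\Delta$, an integer $q\ge2$, and rationals $\beta\in[0,1]$ and $\eps\in(0,1)$ with $(1-\beta)\Delta\le q$. It runs in time polynomial in $q$, $1/\eps$ and the length of the input. With probability at least $3/4$, its output $\widehat Z$ satisfies $e^{-\eps}Z\le\widehat Z\le e^{\eps}Z$.}
\begin{theorem}\label{thm:main}
\statemain
\end{theorem}

The result of \cite{GSV15} says that, unless $\mathrm{NP}=\mathrm{RP}$, there is no FPRAS on $\Delta$-regular graphs when $q\ge4$ is even and $0\le\beta<\beta_c$. We therefore obtain the following.

\begin{corollary}
There is an FPRAS for the number of proper $q$-colourings of graphs of maximum degree at most $q$. Moreover, fix an even $q\ge4$, an integer $\Delta\ge3$ and a rational $\beta\in[0,1]$. If $\mathrm{NP}\ne\mathrm{RP}$, then $Z$ has an FPRAS on graphs of maximum degree at most $\Delta$ if and only if $\beta\ge1-q/\Delta$.
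\end{corollary}

Our sampler is the cluster dynamics of Wang, Swendsen and Koteck\'y \cite{WSK89} (WSK), which is defined in Section~\ref{sec:subgraph}. For $M\subsetneq V$ and $\Lambda\colon M\to[q]$, write $\mu^\Lambda$ for $\mu$ conditioned on agreeing with $\Lambda$.

\begin{theorem}\label{thm:wsk}
Let $\beta\in(0,1]$, and suppose that $\delta:=\min_{v\notin M}\bigl(q-(1-\beta)\deg_G(v)\bigr)$ is positive. For every $\Lambda\colon M\to[q]$, the WSK dynamics for $\mu^\Lambda$ has spectral gap at least $\delta/(q(q-1))$.
\end{theorem}

The bound does not depend on $n$, and it is attained when $q=2$ and $G$ is a single edge. The same analysis covers the Glauber dynamics, which resamples the colour of one random vertex at each step.

\begin{theorem}\label{thm:glauber}
Fix $q\ge2$, $\Delta\ge3$ and $\beta\in(0,1]$ with $\beta>1-q/\Delta$. On all $n$-vertex graphs of maximum degree at most $\Delta$, the Glauber dynamics for $\mu$ has mixing time $O(n\log n)$.
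\end{theorem}

\subsection{Recent developments}

Several papers of 2026 bound the spectral gap of a generator $L$ through a Bochner inequality $\|Lf\|^2\ge\kappa\langle f,Lf\rangle$. For large $\Delta$, Chen and Liu \cite{CL26} reached $(1+o(1))\Delta$ colours on graphs of girth at least five, and also treated the Potts model on such graphs. Yang \cite{Yan26} reached $(1+1/e+o(1))\Delta$ colours on all graphs. Further results near the threshold appear in \cite{Near26}. On random graphs one can go beyond the threshold \cite{Sch26,GZ26}.

The closest work is that of Mizgerd \cite{Miz26}, who proves that the Glauber dynamics for proper colourings mixes rapidly when $q\ge\Delta+2$, and who reports an independent proof by Shi and Shao. Mizgerd introduces a dynamics that flips two-coloured trees and proves a Bochner inequality for it. That inequality is our Lemma~\ref{lem:colour}. His paper concerns $\beta=0$, and its constant $(q-\Delta)/2$ is not positive once $\Delta\ge q$. This is the range in which the threshold $\beta_c$ lies in $[0,1]$.

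\subsection{Algorithm overview}

Take a Potts configuration and keep each bichromatic edge with probability $1-\beta$. The result is a uniformly random proper colouring of a random subgraph. The expected degrees in this subgraph are at most $(1-\beta)\Delta\le q$, but individual degrees may be as large as $\Delta$. Results for colourings of bounded-degree graphs therefore do not apply to it.

Galanis, Goldberg, Guo and Yang \cite{GGGY21} met the same obstacle when they adapted Moitra's algorithm for bounded-degree formulas \cite{Moi19} to random formulas. Their idea is that disagreements travel in connected sets, so a degree bound is needed only on average over such a set. Vertices that cannot be controlled are declared bad and are left alone. Our treatment of the random subgraph above resembles this. Our connected sets are two-coloured trees, and Mizgerd's inequality charges each tree only for its total degree. Components that contain a cycle or a bad vertex are given up.

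The averaging has to be done differently here. In \cite{GGGY21} it comes from a union bound over connected sets, which loses constant factors. Also, our trees are correlated with the subgraph, since their edges are known to be present. We instead average Mizgerd's operator over the subgraph. This creates two error terms: the variance of the operator, and the deviation of the degrees from their averages. The new step, Lemma~\ref{lem:edge}, shows edge by edge that the second term has a favourable sign and pays for the first.

The resulting gap is linear in the distance from the threshold. We can therefore reach the threshold itself by increasing $\beta$ by an inverse polynomial. When $q=\Delta$ and $\beta=0$, a counting version of Brooks' theorem (Lemma~\ref{lem:brooks}) shows that this hardly changes $Z$.

We do not use the linear program of \cite{Moi19,GGGY21}, and our algorithm is randomised. A deterministic scheme for the same range remains open; see \cite{CFGZZ24,SS26} for results with more colours.

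\section{Notation}

For a graph $H$, let $\Omega(H)$ be its set of proper $q$-colourings and let $P(H)=|\Omega(H)|$. Auxiliary graphs may have parallel edges. These count with multiplicity in degrees, and two parallel edges form a cycle. We identify $\omega\subseteq E$ with the graph $(V,\omega)$ and write $\omega_e=\one[e\in\omega]$. A \emph{pair} $\alpha$ is a set of two colours. For vertex weights $w$ we write $w(C)=\sum_{v\in C}w_v$. Appendix~\ref{sec:app} lists the main symbols.

We use one standard fact \cite[Chapter~12]{LP17}. Consider a reversible chain with stationary distribution $\pi$, spectral gap $\lambda$ and no negative eigenvalues. From any start, it is within total variation distance $\eps$ of $\pi$ after $\lceil\lambda^{-1}\log(1/(\eps\min_\sigma\pi(\sigma)))\rceil$ steps.

\section{The random subgraph and bad vertices}\label{sec:subgraph}

Put $p=1-\beta$. An edge $uv$ contributes the factor $\beta+p\one[\sigma_u\ne\sigma_v]$ to the weight of $\sigma$. Expanding the product gives
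\begin{equation}\label{eq:expand}
Z(\beta)=\sum_{\omega\subseteq E}\beta^{|E\setminus\omega|}p^{|\omega|}P(\omega).
\end{equation}
For $\beta>0$, define the joint distribution
\[
\nu(\sigma,\omega)=Z^{-1}\beta^{|E\setminus\omega|}p^{|\omega|}\,\one[\sigma\in\Omega(\omega)].
\]

\begin{observation}\label{obs:joint}
Under $\nu$, the marginal of $\sigma$ is $\mu$. Given $\sigma$, the set $\omega$ contains each bichromatic edge independently with probability $p$, and no other edge. Given $\omega$, the assignment $\sigma$ is uniform on $\Omega(\omega)$.
\end{observation}

\begin{definition}
Let $H$ be a graph with a set $M$ of \emph{bad} vertices, let $\sigma\in\Omega(H)$, and let $\alpha$ be a pair. The \emph{$\alpha$-components} of $\sigma$ are the connected components of $H[\sigma^{-1}(\alpha)]$. A component is \emph{good} if it is a tree and has no bad vertex. To \emph{flip} a component is to exchange the two colours of $\alpha$ on it. The \emph{$\alpha$-cube} of $\sigma$ is the set of colourings obtained by flipping any collection of $\alpha$-components.
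\end{definition}

For each $\alpha$, the $\alpha$-cubes partition $\Omega(H)$. All colourings in a cube have the same $\alpha$-components.

One step of the WSK dynamics for $\mu^\Lambda$, where $\Lambda\colon M\to[q]$, acts on $\sigma$ as follows.
\begin{enumerate}
\item Choose a pair $\alpha$ uniformly at random.
\item Draw $\omega$ from $\nu(\cdot\mid\sigma)$.
\item In the graph $\omega$, flip each $\alpha$-component that avoids $M$ independently with probability $1/2$.
\end{enumerate}
By Observation~\ref{obs:joint}, the last step acts on functions of $(\sigma,\omega)$ as a conditional expectation under $\nu$, which is an orthogonal projection. The chain is therefore reversible and has no negative eigenvalues. Its Dirichlet form at $f$ is the expected variance of $f$ under the flips, averaged over $\alpha$.

\section{Rates and loads}\label{sec:loads}

The operators in this section are those of \cite{Miz26}. Fix a graph $H$ with bad set $M$, and give each vertex $v\notin M$ a \emph{mass} $m_v>0$. We require the masses to be \emph{generic}, meaning linearly independent over $\mathbb Q$. The \emph{rate} of a component $C$ is $\rho(C)=1/m(C)$ if $C$ is good, and $\rho(C)=0$ otherwise. For a set $S$ of components, let $\rho(S)=\max_{C\in S}\rho(C)$, with $\rho(\emptyset)=0$.

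Let $f\colon\Omega(H)\to\mathbb R$, and let $Q$ be an $\alpha$-cube. Record the state of each component by a sign $\xi_C$, and put $\chi_S=\prod_{C\in S}\xi_C$. On $Q$ we have the Fourier expansion $f=\sum_S\hat f(S)\chi_S$. Define, on $Q$,
\[
L_\alpha f=\sum_S\rho(S)\hat f(S)\chi_S,\qquad
J_C=\sum_{S\ni C:\ \rho(S)=\rho(C)}\rho(S)^2\hat f(S)^2 .
\]
Neither depends on which state of a component is called $+1$. We call $J_C$ the \emph{load} of $C$. It is zero unless $C$ is good. Let $J_{\alpha,v}(\sigma)$ be the load of the $\alpha$-component of $\sigma$ containing $v$, or zero if $\sigma_v\notin\alpha$.

Each $L_\alpha$ is symmetric and positive semidefinite for the counting measure on $\Omega(H)$, and so is $L=\sum_\alpha L_\alpha$. Since good components have distinct rates,
\begin{equation}\label{eq:parseval}
\frac1{|Q|}\sum_{\sigma\in Q}(L_\alpha f)^2=\sum_CJ_C .
\end{equation}

\subsection{Merging two components}

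Let $C_1$ and $C_2$ be components of an $\alpha$-cube $Q$. \emph{Merging} them gives a cube $Q^+\subseteq Q$ in which they are replaced by one component $C^+$, as follows.
\begin{itemize}
\item If $C_1\ne C_2$, then $Q^+$ is a half of $Q$ on which $\xi_{C_1}\xi_{C_2}$ is constant. The rate of $C^+$ is $1/(m(C_1)+m(C_2))$ if both components are good, and zero otherwise.
\item If $C_1=C_2$, then $Q^+=Q$ and the rate of $C^+$ is zero.
\end{itemize}
Other components keep their rates. This describes what happens when we add an edge between $C_1$ and $C_2$, or identify a vertex of one with a different vertex of the other, provided some colouring in $Q$ survives. Write $L_\alpha^+$ and $J^+$ for the operator and the loads on $Q^+$.

\begin{lemma}\label{lem:merge}
For every $f\colon Q\to\mathbb R$,
\[
\sum_{\sigma\in Q^+}\Bigl((L_\alpha f-L^+_\alpha f)^2+J^+_{C^+}\Bigr)\le\sum_{\sigma\in Q}\frac{J_{C_1}+J_{C_2}}2 .
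\]
\end{lemma}

\begin{proof}
Suppose that $C_1=C_2$. Then $J^+_{C^+}=0$. The rate of a set $S$ changes only if $C_1\in S$ and $\rho(S)=\rho(C_1)$, and it changes by at most $\rho(S)$. The claim follows from Parseval's identity.

Now let $C_1\ne C_2$, and choose signs so that $\xi_{C_1}=\xi_{C_2}$ on $Q^+$. Since $|Q|=2|Q^+|$, we must bound the average of the left summand over $Q^+$ by $J_{C_1}+J_{C_2}$. Write $\rho_1,\rho_2,\rho_+$ for the rates of $C_1,C_2,C^+$. Fix a set $R$ of other components. Let $c_1,c_2,c_{12}$ be the Fourier coefficients of $f$ at $R\cup\{C_1\}$, $R\cup\{C_2\}$ and $R\cup\{C_1,C_2\}$, and put
\[
r=\rho(R),\quad a_i=\max\{r,\rho_i\},\quad a=\max\{a_1,a_2\},\quad a_+=\max\{r,\rho_+\}.
\]
On $Q^+$, the coefficient of $f$ at $R$ is $\hat f(R)+c_{12}$, and its coefficient at $R\cup\{C^+\}$ is $c_1+c_2$. So $R$ contributes to the average the amount
\begin{equation}\label{eq:three}
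(a-r)^2c_{12}^2+\bigl((a_1-a_+)c_1+(a_2-a_+)c_2\bigr)^2+\one[\rho_+\ge r]\,\rho_+^2(c_1+c_2)^2 .
\end{equation}
Let $x_i=\one[\rho_i>r]\rho_ic_i$. The contribution of $R$ to $J_{C_1}+J_{C_2}$ is at least $\one[a>r]a^2c_{12}^2+x_1^2+x_2^2$. The first term of \eqref{eq:three} is at most $\one[a>r]a^2c_{12}^2$. It remains to bound the other two terms by $x_1^2+x_2^2$.

Suppose that one of the rates, say $\rho_2$, is at most $r$. Then $\rho_+<r$ or $\rho_+=0$, so the third term vanishes and $a_2=a_+=r$. The second term is $(a_1-r)^2c_1^2\le x_1^2$.

Otherwise both rates exceed $r$, and both components are good. The numbers $\theta_i=a_+/\rho_i$ lie in $(0,1)$, and $\theta_1+\theta_2=a_+/\rho_+\ge1$. By Cauchy--Schwarz, the second term is
\[
\bigl((1-\theta_1)x_1+(1-\theta_2)x_2\bigr)^2\le(1-\theta_1)x_1^2+(1-\theta_2)x_2^2 .
\]
The third term is present only if $a_+=\rho_+$. In that case $\theta_1+\theta_2=1$, and the term equals $(\theta_1x_1+\theta_2x_2)^2\le\theta_1x_1^2+\theta_2x_2^2$. Adding the two bounds finishes the proof.
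\end{proof}

\subsection{Key property of the loads}

The next lemma is due to Mizgerd \cite[Proposition~2.4 and the proof of Theorem~2.1]{Miz26}. It makes no assumption on the degrees, so its coefficients may be negative. To keep the paper self-contained we give a proof in Section~\ref{sec:colourings}.

\newcommand{\statecolour}{For every graph $H$, every bad set, all generic masses and every $f\colon\Omega(H)\to\mathbb R$,
\[
\sum_{\sigma\in\Omega(H)}(Lf)(\sigma)^2\ \ge\sum_{\sigma\in\Omega(H)}\sum_{\alpha,v}\frac{q-\deg_H(v)}2\,J_{\alpha,v}(\sigma).
\]}
\begin{lemma}\label{lem:colour}
\statecolour
\end{lemma}

\section{Analysis of the dynamics}\label{sec:analysis}

Throughout this section, $\beta>0$, $M$ and $\delta>0$ are as in Theorem~\ref{thm:wsk}, and $\Ex$ refers to $\nu$. Fix generic masses $m_v\le1$ on $V\setminus M$. A function $f\colon[q]^V\to\mathbb R$ restricts to each $\Omega(\omega)$. Write $L^\omega_\alpha f$, $L^\omega f$ and $J^\omega_{\alpha,v}$ for the quantities of Section~\ref{sec:loads} in the graph $\omega$ with bad set $M$. The \emph{averaged operator} is
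\[
(Kf)(\sigma)=\Ex\bigl[L^\omega f\mid\sigma\bigr].
\]
Since $\langle g,Kf\rangle_\mu=\Ex[g\,L^\omega f]$ and $\sigma$ is uniform given $\omega$, the operator $K$ is self-adjoint and positive semidefinite on $L^2(\mu)$. Moreover,
\begin{equation}\label{eq:form}
\langle f,Kf\rangle_\mu=\sum_\alpha\Ex\sum_S\rho(S)\hat f(S)^2,
\end{equation}
where the coefficients are taken on the $\alpha$-cube of $\sigma$ in $\omega$.

\subsection{The cost of a single edge}

\begin{lemma}\label{lem:edge}
For every edge $e=uv$ and every pair $\alpha$,
\[
p\beta\,\Ex\Bigl[\one\bigl[\{\sigma_u,\sigma_v\}=\alpha\bigr]\bigl(L_\alpha^{\omega\setminus e}f-L_\alpha^{\omega\cup e}f\bigr)^2\Bigr]
\le\Ex\Bigl[(p-\omega_e)\frac{J^\omega_{\alpha,u}+J^\omega_{\alpha,v}}2\Bigr].
\]
\end{lemma}

\begin{proof}
Fix $\omega^-\subseteq E\setminus\{e\}$ and an $\alpha$-cube $Q$ of the graph $\omega^-$. Put $\omega^+=\omega^-\cup\{e\}$. There is a constant $c\ge0$ such that, for all $\sigma\in Q$,
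\[
\nu(\sigma,\omega^-)=c\beta,\qquad\nu(\sigma,\omega^+)=cp\,\one[\sigma_u\ne\sigma_v].
\]
We compare the contributions of $Q\times\{\omega^-,\omega^+\}$ to the two sides. These sets are disjoint and cover the support of $\nu$. Note that $p-\omega_e$ equals $p$ at $\omega^-$ and $-\beta$ at $\omega^+$.

If neither $u$ nor $v$ has its colour in $\alpha$, both contributions are zero. Suppose that exactly one does. Then the left contribution is zero. The edge $e$ is bichromatic throughout $Q$ and does not affect the $\alpha$-components, so the loads in $\omega^-$ and $\omega^+$ agree. The right contribution is thus a multiple of $c\beta p-cp\beta=0$.

Suppose finally that both colours are in $\alpha$. Let $C_1\ni u$ and $C_2\ni v$ be the components in $\omega^-$, and let $Q^+=\{\sigma\in Q:\sigma_u\ne\sigma_v\}$. If $Q^+$ is empty, the left contribution is zero and the right one is non-negative. Otherwise $Q^+$ is an $\alpha$-cube of $\omega^+$, obtained by merging $C_1$ and $C_2$. As $\beta+p=1$, the two contributions are
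\[
cp\beta\sum_{\sigma\in Q^+}(L_\alpha f-L^+_\alpha f)^2
\qquad\text{and}\qquad
c\beta p\sum_{\sigma\in Q}\frac{J_{C_1}+J_{C_2}}2-cp\beta\sum_{\sigma\in Q^+}J^+_{C^+}.
\]
Lemma~\ref{lem:merge} says that the first is at most the second.
\end{proof}

\subsection{Replacing the degrees by their averages}

\begin{lemma}\label{lem:bochner}
For every $f$, we have $\|Kf\|_\mu^2\ge\frac\delta2\langle f,Kf\rangle_\mu$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:colour} to each graph $\omega$, and write
\[
q-\deg_\omega(v)=\bigl(q-p\deg_G(v)\bigr)+\sum_{e\ni v}(p-\omega_e).
\]
Loads are non-negative and vanish at bad vertices. Hence
\begin{equation}\label{eq:lower}
\Ex\bigl[(L^\omega f)^2\bigr]\ge\frac\delta2\sum_{\alpha,v}\Ex J^\omega_{\alpha,v}
+\sum_\alpha\sum_{e=uv}\Ex\Bigl[(p-\omega_e)\frac{J^\omega_{\alpha,u}+J^\omega_{\alpha,v}}2\Bigr].
\end{equation}
On the other hand,
\[
\Ex\bigl[(L^\omega f)^2\bigr]=\|Kf\|_\mu^2+\Ex\Var(L^\omega f\mid\sigma).
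\]
Given $\sigma$, the indicators of the bichromatic edges are independent and have variance $p\beta$. The Efron--Stein inequality \cite{ES81} therefore gives
\[
\Var(L^\omega f\mid\sigma)\le p\beta\sum_{e=uv:\ \sigma_u\ne\sigma_v}\Ex\Bigl[\bigl(L^{\omega\setminus e}f-L^{\omega\cup e}f\bigr)^2\Bigm|\sigma\Bigr].
\]
The edge $uv$ affects $(L_\alpha^\omega f)(\sigma)$ only for $\alpha=\{\sigma_u,\sigma_v\}$. By Lemma~\ref{lem:edge}, the expected conditional variance is thus at most the last sum in \eqref{eq:lower}. It follows that $\|Kf\|_\mu^2\ge\frac\delta2\sum_{\alpha,v}\Ex J^\omega_{\alpha,v}$.

Since the masses are at most one, $|C|\rho(C)\ge1$ for each good component $C$. So on every cube,
\[
\sum_vJ^\omega_{\alpha,v}=\sum_C|C|J_C\ge\sum_S\rho(S)\hat f(S)^2 .
\]
The lemma now follows from \eqref{eq:form}.
\end{proof}

Given $(\sigma,\omega)$, let $\Var_{\alpha,k}f$ be the variance of $f$ when each good $\alpha$-component with at most $k$ vertices is flipped independently with probability $1/2$. Let $\Ex^\Lambda$ denote expectation under $\nu$ conditioned on $\sigma$ agreeing with $\Lambda$.

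\begin{lemma}\label{lem:poincare}
For every $\Lambda\colon M\to[q]$ and every $f$,
\[
\Var_{\mu^\Lambda}f\le\frac2\delta\sum_\alpha\sum_{k\ge1}\frac{\Ex^\Lambda\Var_{\alpha,k}f}{k(k+1)} .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:bochner}, every non-zero eigenvalue of $K$ is at least $\delta/2$. The set $\omega=\emptyset$ has positive probability, and in it every vertex outside $M$ is a good component on its own. By \eqref{eq:form}, functions in the kernel of $K$ therefore depend only on the colours on $M$.

We may assume that $f$ has mean zero under $\mu^\Lambda$ and vanishes at assignments that disagree with $\Lambda$. Then $f$ is orthogonal to the kernel, so $\|f\|_\mu^2\le\frac2\delta\langle f,Kf\rangle_\mu$. The right side of \eqref{eq:form} is continuous in the masses, so we may let them all tend to one. In the limit,
\[
\rho(S)=\sum_{k\ge1}\frac{\one[S\text{ contains a good component with at most $k$ vertices}]}{k(k+1)} .
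\]
The sum of $\hat f(S)^2$ over the sets $S$ in this indicator is the average of $\Var_{\alpha,k}f$ over the cube. This variance is zero unless $\sigma$ agrees with $\Lambda$. Dividing by the probability of that event gives the lemma.
\end{proof}

\subsection{Mixing}

\begin{proof}[Proof of Theorem~\ref{thm:wsk}]
Randomising more components can only increase the expected variance. So $\Ex^\Lambda\Var_{\alpha,k}f$ is at most the expected variance under the WSK flips for the pair $\alpha$. Since $\sum_k1/(k(k+1))=1$, Lemma~\ref{lem:poincare} bounds $\Var_{\mu^\Lambda}f$ by $\frac2\delta\binom q2$ times the Dirichlet form of the WSK dynamics.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:glauber}]
For a partial assignment $\Lambda$, the influence matrix $\Psi^\Lambda$ is indexed by pairs consisting of an unassigned vertex and a colour. Its entry at $((u,i),(v,j))$ is $\mu^\Lambda(\sigma_v=j\mid\sigma_u=i)-\mu^\Lambda(\sigma_v=j)$ if $u\ne v$, and zero if $u=v$. Chen, Liu and Vigoda \cite{CLV21} prove the following for a spin system of full support on a graph of maximum degree at most $\Delta$. If, under every $\Lambda$, all marginals of unassigned vertices are at least $b$ and all eigenvalues of $\Psi^\Lambda$ are at most $\eta$, then the Glauber dynamics mixes in time $O_{\Delta,b,\eta}(n\log n)$.

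Here we can take $b=\beta^\Delta/q$, and Lemma~\ref{lem:poincare} holds for every $\Lambda$ with $\delta=q-p\Delta$. Apply it to $f(\sigma)=\sum_{v\notin M}\phi_v(\sigma_v)$. For $\alpha=\{i,j\}$, a good component $C$ adds $\frac14\bigl(\sum_{v\in C}\pm(\phi_v(i)-\phi_v(j))\bigr)^2$ to $\Var_{\alpha,k}f$ for each $k\ge|C|$. The weights of these $k$ sum to $1/|C|$. By Cauchy--Schwarz,
\[
\Var_{\mu^\Lambda}f\le\frac1{2\delta}\sum_{v\notin M}\sum_{i<j}\bigl(\phi_v(i)-\phi_v(j)\bigr)^2\le\frac q{2\delta b}\sum_{v\notin M}\Ex^\Lambda\phi_v(\sigma_v)^2 .
\]
Let $D$ be the diagonal matrix of marginals. Then $D\Psi^\Lambda$ is symmetric, and
\[
\phi^{\mathsf T}D\Psi^\Lambda\phi=\Var_{\mu^\Lambda}f-\sum_v\Var_{\mu^\Lambda}\phi_v\le\frac q{2\delta b}\,\phi^{\mathsf T}D\phi .
\]
So we can take $\eta=q/(2\delta b)$.
\end{proof}

\section{Properties of proper colourings}\label{sec:colourings}

Sections~\ref{sec:shift}--\ref{sec:allq} prove Lemma~\ref{lem:colour}. They follow Mizgerd's induction \cite[Section~2]{Miz26}, with generic masses in place of a rule for ties. Lemma~\ref{lem:merge} is the estimate that this induction needs at a vertex of degree two, and we do not claim it as new. Section~\ref{sec:brooks} proves the counting version of Brooks' theorem.

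\subsection{Shifting the masses}\label{sec:shift}

Let $q=3$. Inner products are taken with the counting measure on $\Omega(H)$. Put
\[
b_u=\frac{3-\deg_H(u)}2,\qquad W_\alpha=\sum_ub_uJ_{\alpha,u},\qquad W=\sum_\alpha W_\alpha ,
\]
where the loads are those of $f$. We want to show that $\|Lf\|^2\ge\sum_\sigma W(\sigma)$.

Suppose that some vertex $u\notin M$ has $b_u>0$. Among these vertices, let $v$ minimise $m_u/b_u$. Put $t=m_v/b_v$ and $m'=m-tb$. Then $\deg_H(v)\le2$ and $m'_v=0$. Since $b$ is rational, the other masses $m'_u$ are positive and generic.

Let $U$ be the space of functions on $\Omega(H)$ that do not depend on $\sigma_v$. If $h\in U$, then $\hat h(S)=0$ whenever the singleton $\{v\}$ belongs to $S$. Omitting these sets $S$, define $L'_\alpha h$, $L'h$, $W'_\alpha$ and $W'$ as before, using the function $h$ and the masses $m'$. Let $A(\sigma)$ be the number of colours that do not appear on the neighbours of $v$.

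\begin{lemma}[{\cite[Lemma~2.5]{Miz26}}]\label{lem:shift}
There is an $h\in U$ such that $r=Lf-L'h$ is orthogonal to $U$ and
\[
\sum_\sigma W(\sigma)\le\sum_\sigma W'(\sigma)+\sum_\sigma\frac{2b_v}{A(\sigma)}\,r(\sigma)^2 .
\]
\end{lemma}

\begin{proof}
Consider all triples $(\alpha,Q,S)$ in which $Q$ is an $\alpha$-cube and $S$ contains a good component. To each we attach the unit vector $\chi=|Q|^{-1/2}\chi_S$, extended by zero outside $Q$. Let $\calX$ be this indexed family. Let $\calX_0$ be the part with $\{v\}\in S$, and let $\calX_1$ be the rest. Write $T_\chi$ and $T'_\chi$ for the lightest good component in $S$ under $m$ and $m'$ respectively. Put $a_\chi=m(T_\chi)$, $a'_\chi=m'(T'_\chi)$ and $x_\chi=\langle f,\chi\rangle/a_\chi$. Then
\[
Lf=\sum_{\chi\in\calX}x_\chi\chi,\qquad\sum_\sigma W(\sigma)=\sum_{\chi\in\calX}b(T_\chi)x_\chi^2,\qquad L'h=\sum_{\chi\in\calX_1}\frac{\langle h,\chi\rangle}{a'_\chi}\chi .
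\]

Let $\Pi$ be the orthogonal projection onto $U$. The operator $\Pi L'$ is symmetric and positive semidefinite on $U$. A function in its kernel is orthogonal to $\calX_1$. Like every function in $U$, it is also orthogonal to $\calX_0$, and hence to $Lf$. So there is an $h\in U$ with $\Pi L'h=\Pi Lf$. This makes $r$ orthogonal to $U$.

If $\{v\}$ is an $\alpha$-component of $\sigma$, let $r_\alpha(\sigma)=(r(\sigma)-r(\sigma'))/A(\sigma)$, where $\sigma'$ is obtained by flipping it. Otherwise let $r_\alpha(\sigma)=0$. Since $r$ sums to zero over the possible colours of $v$,
\[
\sum_\alpha r_\alpha=r,\qquad\sum_\alpha\|r_\alpha\|^2=\sum_\sigma\frac{2r(\sigma)^2}{A(\sigma)} .
\]
Each $r_\alpha$ is odd in the sign of $\{v\}$, so it is spanned by the orthonormal members of $\calX_0$ with pair $\alpha$. Put $y_\chi=\langle r_\alpha,\chi\rangle$ for these, and $y_\chi=\langle h,\chi\rangle/a'_\chi$ for $\chi\in\calX_1$. Then $\sum_\chi y_\chi\chi=Lf$, and $a'_\chi y_\chi=\langle h,\chi\rangle$ for all $\chi\in\calX$. The right side of the lemma equals $\sum_\chi b(T'_\chi)y_\chi^2$.

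Now sum over $\chi$ the identity
\[
(a-a')(y^2-x^2)=(a+a')(y-x)^2+2(ax-a'y)(y-x).
\]
The last terms add up to $2\langle f-h,\sum_\chi(y_\chi-x_\chi)\chi\rangle=0$. Hence $\sum_\chi(a_\chi-a'_\chi)x_\chi^2\le\sum_\chi(a_\chi-a'_\chi)y_\chi^2$. The minimality of $T'_\chi$ and $T_\chi$ gives $t\,b(T_\chi)\le a_\chi-a'_\chi\le t\,b(T'_\chi)$. Therefore $\sum_\chi b(T_\chi)x_\chi^2\le\sum_\chi b(T'_\chi)y_\chi^2$.
\end{proof}

\subsection{Three colours}

\begin{lemma}\label{lem:three}
Lemma~\ref{lem:colour} holds for $q=3$.
\end{lemma}

\begin{proof}
We use induction on the number of vertices. The claim is trivial if $\Omega(H)$ is empty or if $b_u\le0$ for all $u\notin M$. Otherwise take $v$, $h$ and $r$ from Section~\ref{sec:shift}. By Lemma~\ref{lem:shift}, it suffices to show that
\begin{equation}\label{eq:goal}
\sum_\sigma W'(\sigma)\le\sum_\sigma\Bigl((L'h+r)^2-\frac{2b_v}{A}r^2\Bigr).
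\end{equation}

Let $d=\deg_H(v)$, and let $u_1,\dots,u_d$ be the other ends of the edges at $v$. Let $H_0=H-v$. Every colouring in $\Omega_0=\Omega(H_0)$ extends to $H$, so $h$ is a function on $\Omega_0$. If $d=2$, let $H_1$ be obtained from $H_0$ by identifying $u_1$ and $u_2$ to a vertex $z$. We declare $z$ bad if $u_1=u_2$ or if either is bad, and otherwise give it mass $m'_{u_1}+m'_{u_2}$. We identify $\Omega_1=\Omega(H_1)$ with $\{\tau\in\Omega_0:\tau_{u_1}=\tau_{u_2}\}$, which may be empty. Superscripts $0$ and $1$ refer to the function $h$ on these graphs, with the masses $m'$ and with $b$ computed from their own degrees. The masses are generic, so the induction hypothesis applies to both graphs.

Let $\sigma\in\Omega(H)$ extend $\tau\in\Omega_0$, and put $Y_\alpha=\sum_{i\le d}J^0_{\alpha,u_i}(\tau)$. Each pair $\alpha$ is of one of three types.
\begin{enumerate}
\item[(i)] $\sigma_v\notin\alpha$. The $\alpha$-components are those of $H_0$, and each edge at $v$ lowers $b$ at its other end by $1/2$. So $L'_\alpha h=L^0_\alpha h$ and $W'_\alpha=W^0_\alpha-Y_\alpha/2$.
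\item[(ii)] $\sigma_v\in\alpha$, and $\tau_{u_i}\in\alpha$ for at most one $i$. Then $v$ is isolated or is a leaf of zero mass in its component. So $L'_\alpha h=L^0_\alpha h$ and $W'_\alpha=W^0_\alpha+(b_v-1/2)Y_\alpha$.
\item[(iii)] $\sigma_v\in\alpha$, $d=2$ and $\tau_{u_1}=\tau_{u_2}\in\alpha$. The components and their rates correspond to those of $H_1$. If $z$ is not bad, then $b_{u_1}+b_{u_2}+b_v=b^1_z+1$. So $L'_\alpha h=L^1_\alpha h$ and $W'_\alpha=W^1_\alpha+J^1_{\alpha,z}$.
\end{enumerate}

\textbf{Case $d\le1$.} Each $\tau$ has $A=2b_v=3-d$ extensions, and $L'h=L^0h$ lies in $U$. So the right side of \eqref{eq:goal} is $(3-d)\|L^0h\|^2$. If $Y_\alpha\ne0$, then $d=1$, $b_v=1$ and $\tau_{u_1}\in\alpha$. One extension then has type (i) and the other type (ii), and the terms in $Y_\alpha$ cancel. So the left side is $(3-d)\sum_\tau W^0(\tau)$, and the induction hypothesis gives \eqref{eq:goal}.

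\textbf{Case $d=2$.} Here $b_v=1/2$. A colouring $\tau\notin\Omega_1$ has one extension. For it, the pair $\{\tau_{u_1},\tau_{u_2}\}$ has type (i) and the other pairs have type (ii). A colouring $\tau\in\Omega_1$ has two extensions. The pair avoiding $\tau_{u_1}$ has type (ii) for both, and it has $W^1_\alpha=W^0_\alpha$ and $L^1_\alpha h=L^0_\alpha h$. Each of the other two pairs, $\alpha_1$ and $\alpha_2$, has type (i) for one extension and type (iii) for the other. Thus
\[
\sum_\sigma W'=\sum_{\Omega_0}W^0+\sum_{\Omega_1}W^1+\sum_\alpha\Bigl(\sum_{\Omega_1}J^1_{\alpha,z}-\sum_{\tau\in\Omega_0:\ \tau_{u_1},\tau_{u_2}\in\alpha}\frac{Y_\alpha}2\Bigr).
\]
On $\Omega_1$, put $D_\alpha=L^1_\alpha h-L^0_\alpha h$. Consider an $\alpha$-cube of $H_0$ on which $\tau_{u_1},\tau_{u_2}\in\alpha$. Its intersection with $\Omega_1$ is either empty or is obtained by merging the components of $u_1$ and $u_2$. Lemma~\ref{lem:merge} and the induction hypothesis give
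\begin{equation}\label{eq:left}
\sum_\sigma W'\le\sum_{\Omega_0}(L^0h)^2+\sum_{\Omega_1}\Bigl((L^1h)^2-\sum_\alpha D_\alpha^2\Bigr).
\end{equation}

We compare this with the right side of \eqref{eq:goal}, one $\tau$ at a time. Put $x=(L^0h)(\tau)$. If $\tau\notin\Omega_1$, then $r=0$ at its extension, and the contribution is $x^2$. If $\tau\in\Omega_1$, then on its two extensions $r$ takes values $s$ and $-s$, and $L'h$ takes the values $x+D_{\alpha_1}$ and $x+D_{\alpha_2}$. The contribution is
\begin{multline*}
(x+D_{\alpha_1}+s)^2+(x+D_{\alpha_2}-s)^2-s^2\\
=x^2+(x+D_{\alpha_1}+D_{\alpha_2})^2-D_{\alpha_1}^2-D_{\alpha_2}^2+(s+D_{\alpha_1}-D_{\alpha_2})^2 .
\end{multline*}
Since $x+D_{\alpha_1}+D_{\alpha_2}=(L^1h)(\tau)$, this is at least the contribution of $\tau$ to \eqref{eq:left}. This proves \eqref{eq:goal}.
\end{proof}

\subsection{Any number of colours}\label{sec:allq}

{\renewcommand{\thetheorem}{\ref{lem:colour}}
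\begin{lemma}
\statecolour
\end{lemma}
\addtocounter{theorem}{-1}}

\begin{proof}
For a set $\Gamma$ of three colours, let $L_\Gamma=\sum_{\alpha\subset\Gamma}L_\alpha$. If $\alpha$ and $\alpha'$ are disjoint, then flips for one pair do not change the components of the other. So $L_\alpha$ and $L_{\alpha'}$ commute, and $\langle L_\alpha f,L_{\alpha'}f\rangle\ge0$. Two distinct overlapping pairs lie in exactly one triple, and each pair lies in $q-2$ triples. Hence, also for $q=2$,
\[
\|Lf\|^2\ge\sum_\Gamma\|L_\Gamma f\|^2-(q-3)\sum_\alpha\|L_\alpha f\|^2 .
\]
For each $\Gamma$, fix the set $X=\sigma^{-1}(\Gamma)$ and the colours outside it. What remains is an arbitrary proper $3$-colouring of $H[X]$, to which Lemma~\ref{lem:three} applies.

Let $C$ be a good $\alpha$-component. For $i\notin\alpha$, let $e_i$ count the edges from $C$ to vertices of colour $i$. When $\Gamma=\alpha\cup\{i\}$, the total degree of $C$ in $H[X]$ is $2(|C|-1)+e_i$. Its total degree in $H$ is $2(|C|-1)+\sum_ie_i$. Using \eqref{eq:parseval}, the coefficient of $J_C$ in the resulting lower bound is
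\[
\sum_{i\notin\alpha}\frac{|C|+2-e_i}2-(q-3)=\sum_{v\in C}\frac{q-\deg_H(v)}2 .\qedhere
\]
\end{proof}

\subsection{A counting version of Brooks' theorem}\label{sec:brooks}

The next proof moves an uncoloured vertex along a path, as in \cite{PS95}. It also uses a fact from Lov\'asz's proof of Brooks' theorem \cite{Lov75}. A $2$-connected graph of minimum degree at least three that is not complete has non-adjacent vertices $a$ and $b$, with a common neighbour, whose removal leaves it connected.

\begin{lemma}\label{lem:brooks}
Let $G$ be connected, of maximum degree at most $q$, and neither complete nor a cycle. Then $P(H-e)\le2q^2n\,P(H)$ for every subgraph $H$ of $G$ and every edge $e$ of $H$.
\end{lemma}

\begin{proof}
We may assume that $H$ is connected. If $v$ is an end of $e$, then $P(H-e)\le qP(H-v)$. So it suffices to prove that $P(H-v)\le2qnP(H)$.

Call a colouring of $H-x$ \emph{stuck} if it does not extend to $H$. At most $P(H)$ colourings are not stuck. In a stuck colouring, every colour appears exactly once on the neighbours of $x$. We may then move the colour of any neighbour $y$ to $x$, and for fixed $y$ this is an injection into $\Omega(H-y)$. Thus $P(H-x)\le P(H)+P(H-y)$ for adjacent $x$ and $y$. Following a path, we get $P(H-v)\le(n-1)P(H)+P(H-w)$ for every $w$. It remains to find one vertex $w$ with $P(H-w)\le(1+qn)P(H)$.

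Any vertex of degree less than $q$ will do. Otherwise $H$ is $q$-regular, so $H=G$ and $q\ge3$. If $w$ is a cut vertex, take two of its neighbours in different components of $H-w$. They have the same colour in a $1/q$ fraction of the colourings of $H-w$, and these colourings are not stuck. So $P(H-w)\le qP(H)$.

If $H$ is $2$-connected, take $a$ and $b$ as above, with common neighbour $c$. For $x\notin\{a,b\}$, let $N_x$ count the colourings of $H-x$ in which $a$ and $b$ have the same colour. The same move shows that $N_x\le P(H)+N_y$ for adjacent $x,y\notin\{a,b\}$. Also $N_c\le P(H)$, since none of these colourings is stuck. As $H-a-b$ is connected, $N_x\le nP(H)$ for all $x$. In a stuck colouring of $H-b$, exactly one neighbour $x$ of $b$ has the colour of $a$, and $x\ne a$. Moving this colour to $b$ gives a colouring counted by $N_x$. Hence $P(H-b)\le(1+qn)P(H)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

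We first show that $Z$ changes slowly with $\beta$, even at the threshold.

\begin{lemma}\label{lem:soft}
Let $G$ be connected and neither complete nor a cycle, and suppose that $(1-\beta)\Delta\le q$. For all $x\in[\beta,1]$, we have $Z(x)>0$ and $0\le Z'(x)\le q^2n^3Z(x)$.
\end{lemma}

\begin{proof}
Clearly $Z'\ge0$. If $\Delta>q$, then $x\ge1-q/\Delta\ge1/n$, so $Z'(x)\le|E|Z(x)/x\le n^3Z(x)$.

Suppose that $\Delta\le q$. Then $Z(x)\ge P(G)>0$ by repeated use of Lemma~\ref{lem:brooks}. By \eqref{eq:expand}, $Z(x)$ is the mean of $P(\omega)$ when each edge belongs to $\omega$ independently with probability $1-x$. So $Z'(x)$ is the mean of $\sum_e\bigl(P(\omega\setminus e)-P(\omega\cup e)\bigr)$. By Lemma~\ref{lem:brooks}, each term is at most $2q^2nP(\omega\cup e)\le2q^2nP(\omega)$. There are at most $n^2/2$ terms.
\end{proof}

{\renewcommand{\thetheorem}{\ref{thm:main}}
\begin{theorem}
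\statemain
\end{theorem}
\addtocounter{theorem}{-1}}

\begin{proof}
The partition function is a product over connected components. We can estimate each factor with accuracy $\eps/n$ and make its failure probability at most $1/(4n)$ by taking medians. So we may assume that $G$ is connected. For a cycle, $Z=(q-1+\beta)^n+(q-1)(\beta-1)^n$. For a complete graph, $Z/n!$ is the coefficient of $z^n$ in $\bigl(\sum_{k\le n}\beta^{\binom k2}z^k/k!\bigr)^q$. Both can be computed exactly in polynomial time.

In the remaining cases, put $\gamma=1/\lceil2q^2n^3/\eps\rceil$ and $\beta_0=\beta+\gamma(1-\beta)$. Lemma~\ref{lem:soft} gives
\begin{equation}\label{eq:close}
Z(\beta)\le Z(\beta_0)\le e^{\eps/2}Z(\beta).
\end{equation}
Every $x\in[\beta_0,1]$ satisfies $x\ge\gamma$ and $q-(1-x)\Delta\ge\gamma q$. By Theorem~\ref{thm:wsk} with $M=\emptyset$, the WSK dynamics for $\mu_x$ has spectral gap at least $\gamma/q$. All its stationary probabilities are at least $q^{-n}\gamma^{|E|}$. We can therefore sample from $\mu_x$ in polynomial time, with any inverse polynomial error in total variation.

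We finish with the usual product estimator. Let $\beta_{i+1}=\min\{1,(1+1/|E|)\beta_i\}$. Then $\beta_N=1$ for some $N=O(|E|\log(1/\gamma))$, and $Z(\beta_N)=q^n$. The ratio $Z(\beta_i)/Z(\beta_{i+1})$ is the mean of $(\beta_i/\beta_{i+1})^{\mono(\sigma)}$ under $\mu_{\beta_{i+1}}$, and this random variable lies in $[1/e,1]$. By Hoeffding's inequality, polynomially many samples estimate all $N$ ratios to within factors $e^{\pm\eps/(2N)}$, with probability at least $3/4$. We output $q^n$ times the product of the estimates. By \eqref{eq:close}, this is within a factor $e^{\pm\eps}$ of $Z(\beta)$.
\end{proof}

\begin{remark*}
Since $\mu_{\beta_0}\ge e^{-\eps/2}\mu_\beta$ pointwise, the proof also samples from $\mu_\beta$ at the threshold, on connected graphs that are neither complete nor cycles.

For fixed $q$ and $\beta>0$, one can also allow a set $M$ of $O(\log n)$ vertices that violate the degree bound. Declare them bad and enumerate their colours. For each choice, the bound $Z'(x)\le|E|Z(x)/\beta$ replaces Lemma~\ref{lem:soft}, and Theorem~\ref{thm:wsk} supplies the samples.
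\end{remark*}

\appendix
\section{Notation reference}\label{sec:app}

\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lll}
Name & Description & Reference\\ \hline
$\beta$, $p$ & Weight of a monochromatic edge, and $p=1-\beta$ & Section~\ref{sec:subgraph}\\
$\omega$, $\nu$ & The random subgraph, and its joint law with $\sigma$ & Section~\ref{sec:subgraph}\\
$M$ & The bad vertices & Section~\ref{sec:subgraph}\\
$\delta$ & Least value of $q-p\deg_G(v)$ outside $M$ & Theorem~\ref{thm:wsk}\\
$m$, $\rho$ & Masses and rates & Section~\ref{sec:loads}\\
$L_\alpha$, $L$ & Operators on proper colourings & Section~\ref{sec:loads}\\
$J_C$, $J_{\alpha,v}$ & Loads & Section~\ref{sec:loads}\\
$K$ & The averaged operator & Section~\ref{sec:analysis}
\end{tabular}
\end{center}

\end{document}
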